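\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}{Theorem}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\DD}{{\mathbb D}}
\newcommand{\G}{\Gamma}
\newcommand{\K}{{\mathcal K}}
\newcommand{\I}{{\mathcal I}}
\newcommand{\J}{{\mathcal J}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title{Integrable billiards that are not Liouville}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Glutsyuk, Izmestiev and Tabachnikov proved that the Graves, Poritsky, Liouville and Ivory properties of a foliated Riemannian annulus are equivalent. They conjectured that the Liouville property already follows if the leaves are caustics of a single billiard.

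We disprove this conjecture and classify the analytically integrable billiards near their boundary. Every analytic function that is even in the angle of reflection, and vanishes to exactly second order at angle zero, is the first integral of some billiard. The Liouville billiards are those that preserve the Joachimsthal function. For analytic metrics this is a fifth equivalent property, and it involves only one table.

The conjecture also fails globally. Arbitrarily close to the Euclidean disc there are analytic metrics, not Liouville in any open set, whose billiard is conjugate to the circular one and whose convex caustics fill the punctured disc. More generally, every analytic strictly convex table on the disc is a limit of nowhere Liouville tables with conjugate billiards.
\end{abstract}

\section{Introduction}

\subsection{Caustics and Liouville nets}

Let $\G$ be a closed boundary curve of a Riemannian surface. Assume that $\G$ is \emph{strictly convex}, that is, its geodesic curvature $\kappa$ is positive. A curve is a \emph{caustic} if a billiard trajectory tangent to it remains tangent to it after reflection in $\G$. The standard source of caustics is a \emph{Liouville metric}
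\begin{equation}\label{liou}
(U_1(\xi)-V_1(\eta))\,(U_2(\xi)\,d\xi^2+V_2(\eta)\,d\eta^2),
\end{equation}
whose coordinate lines are said to form a \emph{Liouville net}.

Glutsyuk, Izmestiev and Tabachnikov \cite{GIT}, extending work of Darboux and Blaschke, considered an annulus foliated by closed convex curves. Their main theorem is the equivalence of four properties:
\begin{itemize}
\item[(i)] (Graves) each leaf is a caustic for every leaf outside it;
\item[(ii)] (Poritsky) the leaves are string curves of the inner boundary, and its string diffeomorphisms are shifts in a common parameter;
\item[(iii)] (Liouville) the leaves and their orthogonal trajectories form a Liouville net;
\item[(iv)] (Ivory) every quadrilateral of this net has equal geodesic diagonals.
\end{itemize}
In (i), every leaf serves as a billiard table. They proposed that one table should be enough.

\begin{conjecture}[{\cite[Conjecture 1]{GIT}}]
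If caustics foliate a collar of a strictly convex boundary curve $\G$, then $\G$ is a coordinate line of a Liouville net in a collar.
\end{conjecture}

For the Euclidean metric this is Birkhoff's conjecture. After a long series of partial results, among them \cite{Bi93,KS18,BM22}, a proof was announced in September 2026 \cite{OA26}. On surfaces of constant curvature, a billiard whose entire phase cylinder is foliated by invariant circles is round \cite{Bi93,Bi13}, and a smooth strictly convex billiard with a polynomial integral is bounded by a conic \cite{Gl21}. For variable curvature, the closest work known to us is that of Corsi and Kaloshin \cite{CK18}, on non-Liouville metrics on the torus that are integrable in a cone of directions. It does not involve a boundary.

We show that the conjecture is false, and we determine what takes its place in the analytic category. Throughout, \emph{analytic} means real-analytic up to the boundary.

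\subsection{Integrable billiards near the boundary}

Let $x\in\R/\ell\Z$ be the arc length on $\G$, and let $\theta$ be the angle from the positive tangent to a unit vector, measured towards the interior. The reflection $\sigma$ changes the sign of $\theta$. The billiard map $T$ acts on the pairs $(x,\theta)$.

\begin{definition}
An analytic function $J(x,\theta)$, defined near the circle $\theta=0$, is \emph{admissible} if it is even in $\theta$ and
$$J=\tfrac12D_0(x)\theta^2+O(\theta^4),\qquad D_0>0.$$
The billiard of an analytic metric is \emph{analytically integrable} if $T$ preserves an admissible function for small $\theta$.
\end{definition}

Our first result says that no further restriction on $J$ exists. In orthogonal coordinates $(x,y)$, we write $\theta$ for the angle from $\partial_x$ towards $\partial_y$.

\begin{theorem}\label{thm:class}
Let $J$ be admissible, and let $\beta(y)$ be a positive analytic germ at $y=0$. There is a unique germ along $\G=\{y=0\}$ of an analytic metric
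$$g=A^2dx^2+B^2dy^2,\qquad y\ge0,\quad A(x,0)=1,$$
whose geodesic flow has, near $\theta=0$, an analytic first integral
$$F=y+\tfrac12D(x,y)\theta^2+O(\theta^3)$$
with $F|_{y=0}=J$ and $B(0,y)=\beta(y)D(0,y)^{1/2}$.

The curve $\G$ has curvature $\kappa=D_0^{-3/2}/\beta(0)$, the billiard map preserves $J$, and the curves $y=\mathrm{const}$ are closed strictly convex caustics. Every analytically integrable billiard is of this form near its boundary.
\end{theorem}

The next theorem picks out the Liouville metrics in this family, and so extends the list (i)--(iv).

\begin{theorem}\label{thm:five}
For an analytic metric with strictly convex boundary $\G$, the following are equivalent:
\begin{itemize}
\item[(iii)] $\G$ is a coordinate line of a Liouville net in a collar;
\item[(v)] the billiard map preserves $\kappa^{-2/3}\sin^2\theta$ for small $\theta$.
\end{itemize}
If the billiard map preserves an admissible function $J$, these properties hold if and only if $J$ is a function of $D_0\sin^2\theta$.
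\end{theorem}

In an ellipse, $\kappa^{-1/3}\sin\theta$ is the Joachimsthal integral. Arnold and Tabachnikov \cite{AT20} showed that it characterizes conics in constant curvature. Theorem \ref{thm:five} needs no assumption on the curvature of the surface.

Thus integrable billiards depend on an arbitrary function of two variables, while the Liouville ones depend on functions of one variable. Even a polynomial integral does not force the Liouville property.

\begin{corollary}\label{cor}
The conjecture is false. Every non-constant positive analytic periodic function $\kappa$ is the boundary curvature of an analytic annulus with the following properties: a collar of $\G$ is foliated by caustics, the billiard has an integral cubic in the velocity, and $\G$ is not a coordinate line of a Liouville net.
\end{corollary}

\subsection{Integrable billiards in the disc}

One might hope to save the conjecture by asking for a complete table that is integrable everywhere, or by asking only that the metric be Liouville somewhere. Neither change helps.

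Let $\DD$ be the closed unit disc, and let $\lambda=p\,dq$ be the canonical form on $T^*\DD$.

\begin{definition}
Two metrics on $\DD$ have \emph{equivalent billiards} if there is an analytic diffeomorphism $\Phi$ between their unit cotangent bundles such that $\Phi$ takes oriented geodesics to oriented geodesics, $\Phi$ commutes with $\sigma$ over the boundary, and $\Phi^*\lambda-\lambda=dS$ for a function $S$ that is $\sigma$-invariant over the boundary.
\end{definition}

An equivalence gives an area-preserving conjugacy of the billiard maps, and it preserves the lengths of periodic trajectories. We call a metric \emph{nowhere Liouville} if it does not have the form (\ref{liou}) in any open set.

\begin{theorem}\label{thm:disc}
There is an analytic family of metrics $g_t$ on $\DD$, $|t|<\varepsilon$, with $g_0$ Euclidean, such that:
\begin{itemize}
\item[(a)] the billiard of $g_t$ is equivalent to that of $g_0$; in particular, its entire phase cylinder is foliated by invariant circles;
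\item[(b)] $\DD\setminus\{0\}$ is foliated by the boundary and by closed analytic strictly convex caustics of $g_t$;
\item[(c)] for $t\ne0$, the metric $g_t$ is nowhere Liouville.
\end{itemize}
\end{theorem}

By (c), these metrics have no rotational symmetry. Hence the theorems of Bialy \cite{Bi93,Bi13} do not extend to variable curvature. The phenomenon is not special to the round disc.

\begin{theorem}\label{thm:all}
Let $g$ be an analytic metric on $\DD$ with strictly convex boundary. Every $C^\infty$-neighborhood of $g$ contains an analytic nowhere Liouville metric whose billiard is equivalent to that of $g$.
\end{theorem}

The equivalences that we construct are close to the identity, so they take admissible functions to admissible functions. Every analytic strictly convex Liouville table on the disc, an ellipse for instance, is therefore a limit of counterexamples to the conjecture.

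We leave two questions open. We do not know whether (v) implies (iii) for $C^\infty$ metrics, or whether two nested tables with a common foliation by caustics force the Liouville property.

\subsection{Plan of the paper and of the proofs}

Section \ref{sec:caus} relates first integrals to caustics. Theorem \ref{thm:class} is proved in Section \ref{sec:class}, and Theorem \ref{thm:five} and Corollary \ref{cor} in Section \ref{sec:five}.

In Section \ref{sec:flow} we deform a metric on the disc by the flows of the dispersionless Veselov--Novikov hierarchy \cite{Kr88,KM04}, with a boundary condition that makes them respect the reflection. The relation of the stationary equations to polynomial integrals is discussed by Taimanov \cite{Ta16}. The idea of deforming a Liouville metric by a flow solved with the Cauchy--Kovalevskaya theorem was used by Agapov, Bialy and Mironov \cite{ABM17} for magnetic flows on the torus.

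Theorems \ref{thm:disc} and \ref{thm:all} are proved in Sections \ref{sec:disc} and \ref{sec:all}. The Appendix proves that the flows exist.

\section{Integrals give caustics}\label{sec:caus}

For a metric $A^2dx^2+B^2dy^2$, the unit speed geodesics satisfy
$$\dot x=\frac{\cos\theta}{A},\qquad \dot y=\frac{\sin\theta}{B},\qquad \dot\theta=\frac{A_y\cos\theta-B_x\sin\theta}{AB}.$$
The curves $y=\mathrm{const}$ have curvature $-A_y/(AB)$. A function $F(x,y,\theta)$ is a first integral if and only if the expression
\begin{equation}\label{E}
E(F)=B\cos\theta\,F_x+A\sin\theta\,F_y+(A_y\cos\theta-B_x\sin\theta)F_\theta
\end{equation}
vanishes.

In the three lemmas of this section, the metric is analytic and $\G$ is strictly convex.

\begin{lemma}\label{lem:fiber}
An analytic $T$-invariant function, defined near $\theta=0$ and vanishing on one fiber $x=x_0$, vanishes identically.
\end{lemma}

\begin{proof}
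The billiard map has the familiar expansion
$$T(x,\theta)=\big(x+2\theta/\kappa+O(\theta^2),\ \theta+q(x)\theta^2+O(\theta^3)\big),$$
with $q$ analytic. Suppose that $c(x)\theta^m+O(\theta^{m+1})$ is invariant. The terms of order $m+1$ give $2c'/\kappa+mqc=0$. So $c(x_0)=0$ implies $c\equiv0$, and the function has no nonzero Taylor coefficient in $\theta$.
\end{proof}

The next lemma is the analytic form of a fold argument used in \cite{PU05}.

\begin{lemma}\label{lem:ext}
A $T$-invariant admissible function $J$ is the restriction to $\G$ of a unique analytic first integral $F$ of the geodesic flow, defined near the positive unit tangent vectors of $\G$.
\end{lemma}

\begin{proof}
Extend the metric slightly across $\G$. Near a tangent vector of $\G$, take flow-box coordinates $(\gamma,\tau)$, where $\gamma\in\R^2$ labels the geodesics and $\tau$ is time. By strict convexity and the Weierstrass preparation theorem, we can shift $\tau$ so that the vectors based on $\G$ form a surface $\tau^2=\Delta(\gamma)$. This surface is regular, so $d\Delta\neq0$.

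By Weierstrass division, $J=F(\gamma)+\tau F_1(\gamma)$ on this surface. Since $J$ is even and $T$-invariant, it has the same value at both ends of a short chord. Hence $F_1$ vanishes where $\Delta>0$, and so $F_1\equiv0$. The function $F$ is determined by $J$ on the open set $\Delta>0$. It is therefore unique, and the local extensions agree.
\end{proof}

\begin{lemma}\label{lem:caus}
Let $F$ be as in Lemma \ref{lem:ext}. A collar of $\G$ has analytic orthogonal coordinates $(x,y)$, $y\geq0$, in which $x$ is the arc length on $\G=\{y=0\}$ and $F=y+O(\theta^2)$. The curves $y=\mathrm{const}$ are closed strictly convex caustics.
\end{lemma}

\begin{proof}
Since $D_0>0$, the restriction of $F$ to each unit circle near $\G$ has a unique critical point $v$ near the tangent direction, and $v$ is an analytic vector field. Put $y=F(v)$. At $v$, both the vertical derivative of $F$ and its derivative along the geodesic flow vanish. Hence $dy(v)=0$.

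Write (\ref{E}) in Fermi coordinates and take the coefficient of $\theta$ on $\G$. This shows that the inward normal derivative of $y$ equals $\kappa D_0>0$. So the level curves of $y$ foliate a collar and are tangent to $v$. Near $\G$ they are closed and strictly convex. Extend $x$ to be constant along their orthogonal trajectories. Then $F=y+O(\theta^2)$.

A short positively oriented chord is tangent to the level curve on which $y$ attains its maximum along the chord. The value of $F$ on the chord equals this maximum, and reflection does not change $F$. So the level curves are caustics. The other orientation follows by reversing time.
\end{proof}

\section{Every admissible function is an integral}\label{sec:class}

We use the abstract Cauchy--Kovalevskaya theorem in the following form.

\begin{proposition}[Nirenberg \cite{Ni72}, Nishida \cite{Ns77}]\label{CK}
Let $\B_\rho$, $\rho_0\le\rho\le\rho_1$, be complex Banach spaces with $\B_\rho\subset\B_{\rho'}$ and $\|\cdot\|_{\rho'}\le\|\cdot\|_\rho$ for $\rho'<\rho$. Let $U_0\in\B_{\rho_1}$, and let $\varepsilon,C>0$. Suppose that, for all $\rho'<\rho$, the map $N(t,U)$ sends $\{|t|<\varepsilon,\ \|U-U_0\|_\rho<\varepsilon\}$ holomorphically to $\B_{\rho'}$, and that its norm and its Lipschitz constant in $U$ are at most $C/(\rho-\rho')$. Then, for each $\rho<\rho_1$, the problem $\dot U=N(t,U)$, $U(0)=U_0$, has a unique solution in $\B_\rho$ that is holomorphic near $t=0$.
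\end{proposition}

We regard $E(F)=0$ as an evolution equation in $y$ for the integral and the metric together. Write
$$F=y+f,\qquad f=\tfrac12D\theta^2+b\,\theta^3+O(\theta^4).$$
Expanding (\ref{E}) gives
\begin{equation}\label{exp}
E(F)=(A+DA_y)\,\theta+\big(\tfrac12BD_x-DB_x+3bA_y\big)\theta^2+O(\theta^3).
\end{equation}
The first two coefficients vanish if and only if
\begin{equation}\label{low}
A_y=-A/D,\qquad (BD^{-1/2})_x=-3AbD^{-5/2}.
\end{equation}
The second equation has a periodic solution $B$ only if its right-hand side has mean zero. We first subtract the mean, and later show that it was zero. Put
\begin{equation}\label{B}
\mu=\frac3\ell\int_0^\ell AbD^{-5/2}dx,\qquad
B=D^{1/2}\Big(\beta(y)+\int_0^x\big(\mu-3AbD^{-5/2}\big)dx\Big),
\end{equation}
and consider the system
\begin{equation}\label{sys}
A_y=-A/D,\qquad E(F)=-\mu D^{3/2}\sin^2\theta,\qquad (A,f)|_{y=0}=(1,J).
\end{equation}

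\begin{lemma}\label{lem:solve}
System (\ref{B}), (\ref{sys}) has a unique analytic solution near $y=\theta=0$ that is periodic in $x$ and satisfies $f=O(\theta^2)$.
\end{lemma}

\begin{proof}
Solved for $f_y$, the second equation of (\ref{sys}) reads
\begin{equation}\label{fy}
f_y=-1-\frac{B\cos\theta\,f_x-(AD^{-1}\cos\theta+B_x\sin\theta)f_\theta+\mu D^{3/2}\sin^2\theta}{A\sin\theta}.
\end{equation}
By (\ref{exp}) and (\ref{B}), the numerator is $-A\sin\theta+O(\theta^3)$ whenever $f=O(\theta^2)$. So the right-hand side of (\ref{fy}) is regular at $\theta=0$, and it is again $O(\theta^2)$.

Let $\B_\rho$ consist of the pairs $(A(x),f(x,\theta))$ with $f=O(\theta^2)$ that are $\ell$-periodic, holomorphic in $\{|\im x|<\rho,\ |\theta|<\rho\}$, and bounded there together with their first derivatives. Choose $\rho_1<1$ so small that $(1,J)\in\B_{\rho_1}$ and $\re D_0$ has a positive lower bound in the strip. Put $\rho_0=\rho_1/2$.

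On a small ball about $(1,J)$ in $\B_\rho$, the functions
$$A^{\pm1},\quad D^{\pm1/2},\quad D_x,\quad b,\quad \mu,\quad B,\quad B_x,\quad f_x,\quad f_\theta$$
are bounded and depend holomorphically on $(y,A,f)$, uniformly in $\rho$. Division by $\sin\theta$ is bounded in the supremum norm by the maximum principle. Thus $-A/D$ and the right-hand side of (\ref{fy}) are bounded and Lipschitz in the supremum norm on the same domain. By the Cauchy estimates, passing to the norm of $\B_{\rho'}$ costs a factor $C/(\rho-\rho')$.

Proposition \ref{CK} now gives a solution. Its Taylor coefficients in $y$ are determined recursively, so it is real and unique.
\end{proof}

\begin{lemma}\label{lem:mu}
For this solution, $\mu(y)\equiv0$.
\end{lemma}

\begin{proof}
For every function $\chi$, one has
$$E(\chi)=(B\cos\theta\,\chi)_x+(A\sin\theta\,\chi)_y+\big((A_y\cos\theta-B_x\sin\theta)\chi\big)_\theta.$$
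Take the Lipschitz function $\chi=\min(F-c,0)$, with $c>0$ small. Since $D>0$, its support in $\{y\ge0\}$ is a small compact neighborhood of the circle $y=\theta=0$. The divergence theorem gives
$$\int_{y\ge0,\ F<c}\mu(y)D^{3/2}\sin^2\theta\,dx\,dy\,d\theta=\int\sin\theta\,\min(J-c,0)\,dx\,d\theta.$$
The right-hand side is zero because $J$ is even in $\theta$. If the analytic function $\mu$ were not identically zero, it would have a constant sign for small $y>0$, and the left-hand side would be nonzero for small $c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:class}]
By Lemmas \ref{lem:solve} and \ref{lem:mu}, $F$ is a first integral of the metric $A^2dx^2+B^2dy^2$. On $\G$ one has $B=\beta(0)D_0^{1/2}$, so
$$\kappa=-\frac{A_y}{AB}=\frac1{DB}=\frac{D_0^{-3/2}}{\beta(0)}>0.$$
Since $J$ is even, $T$ preserves it. The curves $y=\mathrm{const}$ are caustics by Lemma \ref{lem:caus}.

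Any metric and integral as in the statement satisfy (\ref{low}). Periodicity of $B$ gives $\mu=0$, so they solve (\ref{B}), (\ref{sys}). This proves uniqueness. Finally, Lemmas \ref{lem:ext} and \ref{lem:caus} bring every analytically integrable billiard to this form.
\end{proof}

\section{Joachimsthal is equivalent to Liouville}\label{sec:five}

By a \emph{form of degree $n$} we mean a homogeneous polynomial of degree $n$ in $\cos\theta,\sin\theta$. The following lemma is a local analytic counterpart of the main step in tensor tomography on surfaces \cite{PSU13}.

\begin{lemma}\label{lem:poly}
In Theorem \ref{thm:class}, if $J$ is a form of degree $n$ for each $x$, then $F$ is a form of degree $n$ for each $(x,y)$.
\end{lemma}

\begin{proof}
Put $F_k=\partial_y^kF|_{y=0}$, and suppose that $F_0,\dots,F_k$ are forms of degree $n$. Apply $\partial_y^k$ to $E(F)=0$ at $y=0$. This shows that $\sin\theta\,F_{k+1}$ is a form of degree $n+1$. It vanishes at $\theta=0$, so as a form it is divisible by $\sin\theta$. Hence $F_{k+1}$ is a form of degree $n$. The lemma follows by induction and analyticity.
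\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:five}]
Suppose that an arc of $\G$ is a line $\eta=\mathrm{const}$ of the metric (\ref{liou}). We may assume that $U_1>V_1$. The geodesic flow has the classical integral $V_1+(U_1-V_1)\sin^2\theta$. Along the arc, $V_1$ is constant, and $\kappa$ is a constant multiple of $(U_1-V_1)^{-3/2}$. This proves (v).

Conversely, assume (v), and apply Theorem \ref{thm:class} and Lemma \ref{lem:poly} to $J=\frac12\kappa^{-2/3}\sin^2\theta$. The integral is a quadratic form equal to $y+O(\theta^2)$, so $F=y+\frac12D\sin^2\theta$. The three coefficients of the cubic form $E(F)$ give
$$A+DA_y=0,\qquad BD_x=2DB_x,\qquad D_y=-2.$$
Hence $D=D_0(x)-2y$, $A^2=D/D_0$ and $B^2=\beta^2D$. The metric is
$$g=(D_0(x)-2y)\Big(\frac{dx^2}{D_0(x)}+\beta(y)^2dy^2\Big),$$
which proves (iii).

Now let $J$ be any invariant admissible function, and put $J_0=D_0\sin^2\theta$. By Theorem \ref{thm:class}, $D_0$ is a constant multiple of $\kappa^{-2/3}$, so (v) says that $J_0$ is invariant. On the fiber $x=0$ one has $J=\psi(J_0)$, where $\psi$ is an invertible analytic germ. If $J_0$ is invariant, then $J=\psi(J_0)$ everywhere by Lemma \ref{lem:fiber}. Conversely, if $J$ is a function of $J_0$, then this function is $\psi$, and $J_0=\psi^{-1}(J)$ is invariant.
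\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Apply Theorem \ref{thm:class} with $\beta=1$ and
$$J=\tfrac12\kappa^{-2/3}\cos\theta\,\sin^2\theta.$$
The integral is cubic by Lemma \ref{lem:poly}. Since $\kappa$ is not constant, $\cos\theta$ is not constant along the level curves of $\kappa^{-2/3}\sin^2\theta$ with $\theta>0$. So $J$ is not a function of $D_0\sin^2\theta$, and Theorem \ref{thm:five} applies.
\end{proof}

\section{Deformations that preserve the billiard}\label{sec:flow}

By uniformization and Schwarz reflection, every analytic metric on $\DD$ can be written as $u\,|dz|^2$, with $u$ positive and analytic on $\DD$. Let $p_1,p_2$ be the momenta dual to $\re z,\im z$, and put
$$\zeta=p_1-ip_2,\qquad H=\tfrac12(|\zeta|^2-u).$$
The unit cotangent bundle is $\Sigma=\{H=0\}$. Write $\partial=\partial_z$ and $\bar\partial=\partial_{\bar z}$. The Hamiltonian field of a real function $P$ is
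\begin{equation}\label{XP}
X_P=2\big(P_\zeta\,\partial+P_{\bar\zeta}\,\bar\partial-P_z\,\partial_\zeta-P_{\bar z}\,\partial_{\bar\zeta}\big).
\end{equation}
The orbits of $X_H$ on $\Sigma$ are the geodesics, up to parametrization. For a function $h$ on $\DD$ and $j\ge1$, one has on $\Sigma$
\begin{equation}\label{XH}
X_H(h\zeta^j)=\bar\partial h\ \zeta^{j+1}+\nabla_jh\ \zeta^{j-1},\qquad\text{where }\ \nabla_jh=u\,\partial h+j\,u_zh.
\end{equation}

Over the boundary, write $z=e^{i\varphi}$ and $iz\zeta=L+iR$. Here $L$ is the angular momentum and $R$ is the radial momentum, and $\sigma$ changes the sign of $R$. So $\re(h\zeta^j)$ is $\sigma$-invariant if and only if
\begin{equation}\label{bc}
h/(iz)^j\ \text{ is real on }|z|=1.
\end{equation}
The holomorphic functions satisfying (\ref{bc}) are polynomials of degree at most $2j$. They form a real vector space $V_j$ of dimension $2j+1$.

For odd $j$ and analytic $f$, let $S_jf$ be the solution $h$ of $\bar\partial h=f$ that satisfies (\ref{bc}) and whose boundary values contain none of the harmonics $1,z,\dots,z^{2j}$. It is unique, because two solutions differ by an element of $V_j$. The Appendix gives a formula for $S_j$ and proves the next statement.

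\begin{proposition}\label{prop:flow}
Let $u_0>0$ be analytic on $\DD$, let $n\ge3$ be odd, and let $h\in V_n$. The system
\begin{equation}\label{dvn}
h_n=h,\qquad h_{j-2}=-S_{j-2}\nabla_jh_j\quad(j=n,n-2,\dots,3),\qquad \dot u=-2\re\partial(uh_1)
\end{equation}
has, for small $t$, a positive solution $u_t$ with initial value $u_0$. The functions $u_t$ and $h_j$ are analytic in $(t,z)$. If $u_0$ is an even function of $z$ and $h$ is odd, then $u_t$ is even and all the $h_j$ are odd.
\end{proposition}

A subscript $t$ will always mark the parameter of a family, and a dot the derivative in $t$.

\begin{lemma}\label{lem:equiv}
The metrics $u_t|dz|^2$ have equivalent billiards. If all the $h_j$ vanish at $z=0$, the equivalences $\Phi_t\colon\Sigma_0\to\Sigma_t$ can be chosen to preserve the fiber over $0$.
\end{lemma}

\begin{proof}
Put $P=\re\sum_jh_j\zeta^j$. By (\ref{XH}) and (\ref{dvn}), the sum for $X_HP$ telescopes, and on $\Sigma_t$
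$$X_HP=\re\nabla_1h_1=\re\partial(uh_1)=\dot H.$$
Since $X_PH=-X_HP$, the field $\partial_t+X_P$ is tangent to the union of the $\Sigma_t$.

We correct this field to make it tangent to the boundary. Over $|z|=1$, the polynomial $P$ is even in $R$, by (\ref{bc}). So $Q=R^{-1}\partial_RP$ is a polynomial in the momenta, also even in $R$. Extend its coefficients harmonically to $\DD$ and multiply them by $|z|^2$. The resulting function $Q$ is analytic in all variables, including $t$. Put
$$Y=X_P-QX_H.$$
The field $\partial_t+Y$ is still tangent to the union of the $\Sigma_t$, and over the boundary
$$Y(|z|^2/2)=\partial_RP-QR=0.$$
Its flow therefore defines analytic diffeomorphisms $\Phi_t\colon\Sigma_0\to\Sigma_t$.

Along $\Sigma_t$, the field $Y$ is the Hamiltonian field of $\widetilde P=P-QH$. Cartan's formula gives
$$\Phi_t^*\lambda-\lambda=dS_t,\qquad \dot S_t=(\lambda(Y)-\widetilde P)\circ\Phi_t,\qquad S_0=0.$$
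So $\Phi_t$ preserves the kernel of $d\lambda$. It takes geodesics to geodesics, and it preserves their orientation by continuity in $t$.

Over the boundary, $Y\varphi=\partial_L\widetilde P$ and $YL=-\partial_\varphi\widetilde P$ are even in $R$. The functions $(t,\varphi,L)$ are local coordinates on the union of the boundaries $\partial\Sigma_t$ wherever $R\ne0$. Hence $\partial_t+Y$ is $\sigma$-invariant there, and by continuity also where $R=0$. So $\Phi_t$ commutes with $\sigma$. Since $\lambda(Y)=L\cdot Y\varphi$ over the boundary, $S_t$ is $\sigma$-invariant.

Finally, if all $h_j(0)=0$, then $Yz=2P_\zeta-Q\bar\zeta$ vanishes at $z=0$.
\end{proof}

\section{Total integrability does not imply Liouville}\label{sec:disc}

We need a test for the Liouville property. On $\Sigma$, a quadratic form in the momenta can be written as $\re(a\zeta^2)+b$, with $b$ real. By (\ref{XH}), it is a first integral if and only if $a$ is holomorphic and $\bar\partial b=-\frac12\nabla_2a$. On a simply connected domain, a real solution $b$ exists if and only if $\partial\nabla_2a$ is real. This is the classical equation
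\begin{equation}\label{kill}
\im\,(ua''+3u_za'+2u_{zz}a)=0.
\end{equation}
Let $\K(u)$ be the real vector space of its solutions that are holomorphic in a neighborhood of $\DD$.

\begin{lemma}\label{lem:kill}
If $\K(u)=0$, then $u|dz|^2$ is nowhere Liouville. If $u_t$ is an analytic family, then there are $r\le6$ analytic families $a_t^1,\dots,a_t^r\in\K(u_t)$ that are linearly independent for all small $t$ and form a basis of $\K(u_t)$ for all small $t\ne0$.
\end{lemma}

\begin{proof}
Extend $u$ to a holomorphic function of the independent variables $z,\bar z$. Choose $\delta>0$ such that $u(z,\bar z_0)$ is defined and nonzero for $z_0\in\DD$ and $|z-z_0|<\delta$. For a family, choose $\delta$ independent of small $t$.

Let $a$ solve (\ref{kill}) near $z_0$. Complexify the equation and set $\bar z=\bar z_0$. This gives
\begin{equation}\label{ode}
ua''+3u_za'+2u_{zz}a=u\,\overline{a''(z_0)}+3u_{\bar z}\,\overline{a'(z_0)}+2u_{\bar z\bar z}\,\overline{a(z_0)},
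\end{equation}
where $u$ and its derivatives are evaluated at $(z,\bar z_0)$. This is a linear ordinary differential equation in $z$. Hence $a$ is determined by its $2$-jet at $z_0$, and it extends to the disc $|z-z_0|<\delta$. By continuation along paths and the monodromy theorem, $a$ extends to an element of $\K(u)$. A Liouville metric has an integral with $a\not\equiv0$, so the first statement follows.

For a family, take a $2$-jet in $\C^3=\R^6$ and solve (\ref{ode}) at $z_0=0$ with these data. The solution lies in $\K(u_t)$ and has the given jet if and only if a collection of real linear forms vanish on the jet. These forms come from the Taylor coefficients of (\ref{kill}) and from the value of $a''(0)$, and they are analytic in $t$.

Their common kernel over the ring $\R\{t\}$ of convergent series is a saturated submodule of $\R\{t\}^6$. It is a free direct summand, because $\R\{t\}$ is a principal ideal domain. A basis of it is independent at $t=0$, and it spans the kernel for small $t\neq0$. Repeated use of (\ref{ode}) shows that the corresponding solutions are analytic in $(t,z)$ on all of $\DD$.
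\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:disc}]
Apply Proposition \ref{prop:flow} with
$$u_0=1,\qquad n=5,\qquad h=z^9-z,$$
and put $g_t=u_t|dz|^2$. Statement (a) is Lemma \ref{lem:equiv}. The $h_j$ are odd, so $\Phi_t$ preserves the fiber over $0$.

\medskip
(b) Let $I_t$ be the Euclidean angular momentum composed with $\Phi_t^{-1}$. It is a first integral of the billiard of $g_t$, and it vanishes over $z=0$. Write $z=re^{i\varphi}$, and let $\psi$ be the direction of the momentum. Then $I_t/r$ is analytic in $(t,r,\varphi,\psi)$ for $0\le r\le1$, and at $t=0$ it equals $\sin(\psi-\varphi)$.

So, for small $t$, the restriction of $I_t$ to the fiber over $z\ne0$ attains its maximum at a unique vector $v$. One has $I_t(-v)<0$, and
$$m:=I_t(v)=r\,\omega(t,r,\varphi),$$
where $\omega$ is analytic for $0\le r\le1$ and equals $1$ at $t=0$. The map $\Phi_t$ preserves the circle of positive tangents to the boundary, on which $I_0$ attains its global maximum $1$. Hence $m=1$ on the boundary.

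By the implicit function theorem, the curves $m=c$, $0<c\le1$, foliate $\DD\setminus\{0\}$. They have the form $r=c\,\nu(t,c,\varphi)$, where $\nu$ is analytic for $0\le c\le1$ and equals $1$ at $t=0$. Dilate such a curve by $1/c$. It becomes $C^2$-close to the unit circle, in a metric $u_t(cz)|dz|^2$ that is $C^1$-close to the Euclidean one, uniformly in $c$. So all these curves are strictly convex for small $t$. As in Lemma \ref{lem:caus}, they are tangent to $v$.

Take a chord tangent to the curve $m=c<1$ in the direction $v$. Then $I_t=c$ on this chord and on the adjacent chords of the billiard trajectory. An adjacent chord avoids $0$, since $c\neq0$. It is tangent to the leaf on which $m$ attains its minimum along it. The direction of tangency is $v$, since $I_t(-v)<0$, and so this leaf is $m=c$. The other orientation follows by reversing time.

\medskip
(c) At $t=0$, system (\ref{dvn}) gives
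$$h_3=-9z^8\bar z+8z^7+\bar z,\qquad h_1=36z^7\bar z^2-56z^6\bar z+20z^5.$$
Indeed, $\bar\partial h_3=-h'$ and $\bar\partial h_1=-\partial h_3$, and the boundary values are $z^{-1}-z^7$ and $0$. Hence, at $t=0$,
$$\dot u=-2\re\,(252z^6\bar z^2-336z^5\bar z+100z^4),\qquad K:=\partial\bar\partial\dot u=1680\,(z^4+\bar z^4)+O(|z|^6).$$

By Lemma \ref{lem:kill}, it suffices to rule out an analytic family $a_t\in\K(u_t)$ with $a_0\ne0$. At $t=0$, equation (\ref{kill}) says that $a_0''$ is real, so $a_0=c_2z^2+c_1z+c_0$ with $c_2\in\R$. Divide (\ref{kill}) by $u$ and differentiate in $t$ at $t=0$:
$$\im\,(\dot a''+3\dot u_za_0'+2\dot u_{zz}a_0)=0.$$
Now apply $\partial\bar\partial$. This removes $\dot a''$. Since $Ka_0''$ is real, we obtain $\im\,(5K_za_0'+2K_{zz}a_0)=0$, that is,
$$\im\,(24c_0z^2+44c_1z^3+64c_2z^4)=O\big(|c_0||z|^4+|c_1||z|^5+|c_2||z|^6\big).$$
The terms of degrees $2$, $3$ and $4$ give, in turn, $c_0=0$, $c_1=0$ and $c_2=0$. This contradicts $a_0\neq0$.
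\end{proof}

\section{Every table is a limit of non-Liouville tables}\label{sec:all}

For a general metric, we replace the last computation by a dimension count. For even $N$, let $\I_N$ be the space of first integrals of the geodesic flow on $\Sigma$ of the form $\re\sum c_j\zeta^j$, where $j=0,2,\dots,N$ and the $c_j$ are analytic on $\DD$. We call $c_N$ the \emph{top coefficient}. After homogenization, these integrals are Killing tensors of degree $N$. The classical bound for Killing tensors on a surface \cite{Th86} is
\begin{equation}\label{bound}
\dim\I_N\le\tfrac12(N+1)(N+2).
\end{equation}

\begin{lemma}\label{lem:drop}
Suppose that the boundary is strictly convex for $u_0|dz|^2$ and that $\K(u_0)\ne0$. Then there are $n$ and $h\in V_n$ for which the solution of (\ref{dvn}) satisfies $\dim\K(u_t)<\dim\K(u_0)$ for all small $t\ne0$.
\end{lemma}

\begin{proof}
Suppose not. Fix $0\ne a\in\K(u_0)$ and a corresponding integral $F=\re(a\zeta^2)+b$. By Lemma \ref{lem:kill}, for each odd $n\geq3$ and each $h\in V_n$, the integral $F$ extends to an analytic family $F_t=\re(a_t\zeta^2)+b_t$ of integrals of the metrics $u_t|dz|^2$.

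All the functions $F_t\circ\Phi_t$ are first integrals of the geodesic flow on $\Sigma_0$. So is their derivative at $t=0$,
$$G_h=(\partial_t+Y)F_t\big|_{t=0}=\dot F+X_PF.$$
By (\ref{XP}), $G_h$ belongs to $\I_{n+1}$ and has the top coefficient
$$W_n(h)=nha'-2h'a.$$
The equation $W_n(h)=0$ is a linear differential equation of first order, so the kernel of $W_n$ has real dimension at most $2$. In each of two cases we shall contradict (\ref{bound}).

\medskip
{\bf Case 1:} $a\notin V_2$. Then $V_n\cap aV_{n-2}=0$. Indeed, if $h=ak$ with nonzero $h\in V_n$ and $k\in V_{n-2}$, then $a/(iz)^2$ is real on the boundary.

For $n\ge5$ and $k\in V_{n-2}$, the integral $2FG_k\in\I_{n+1}$ has the top coefficient $aW_{n-2}(k)=W_n(ak)$. So the top coefficients of $\I_{n+1}$ include $W_n(V_n\oplus aV_{n-2})$, a space of dimension at least
$$(2n+1)+(2n-3)-2=4n-4.$$
Summing over odd $n<N$ gives $\dim\I_N\ge N^2-O(N)$, which contradicts (\ref{bound}) for large $N$.

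\medskip
{\bf Case 2:} $a\in V_2$. For a function $G$ on $\Sigma$, define its \emph{defect} over the boundary by $\delta G=G-G\circ\sigma$. One has
$$\delta F_t=-4\im\big(a_t/(iz)^2\big)\,LR,$$
and this vanishes at $t=0$. Since $\partial_t+Y$ commutes with $\sigma$, the defect of $G_h$ has the form $c(\varphi)LR$.

Let $\J_N\subset\I_N$ be the subspace of integrals whose defect has this form. Counting the top coefficients $W_n(V_n)$ gives
$$\dim\J_N\ge\sum_{3\le n<N,\ n\text{ odd}}(2n-1)=\tfrac12N^2-O(N).$$

An integral with zero defect restricts to a $T$-invariant function over the boundary. If it vanishes on one boundary fiber, then by Lemma \ref{lem:fiber} it vanishes on all short chords, and hence everywhere. On one fiber it is a combination of $\cos j\theta$, $j=0,2,\dots,N$. So the kernel of $\delta$ in $\I_N$ has dimension at most $N/2+1$, and
$$\dim\delta\J_N\ge\tfrac12N^2-O(N).$$

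Since $\delta F=0$, one has $\delta(FG)=F\,\delta G$. Thus $\delta\I_N$ contains both $\delta\J_N$ and $F\,\delta\J_{N-2}$. The function $F$ is non-constant on all but finitely many boundary fibers. So multiplication by $F$ is injective, and an identity $c(\varphi)LR=F\,\tilde c(\varphi)LR$ forces $c=\tilde c=0$. The two subspaces therefore meet only in zero. Again $\dim\I_N\ge N^2-O(N)$, which contradicts (\ref{bound}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:all}]
Apply Lemma \ref{lem:drop} repeatedly, each time with $t$ small enough to keep the boundary strictly convex and the metric in the given neighborhood. After at most six steps, $\K=0$. The resulting metric is nowhere Liouville by Lemma \ref{lem:kill}, and its billiard is equivalent to the original one by Lemma \ref{lem:equiv}.
\end{proof}

\appendix
\section{Existence of the flows: Zernike series}

To prove Proposition \ref{prop:flow}, we need norms in which $S_j$ gains a full derivative. Such norms come from the Zernike polynomials, whose use as the basis of a Banach algebra we take from Arioli and Koch \cite{AK19}. These polynomials are defined by
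$$\mathcal Z=\sum_{p,q\ge0}Z_{p,q}\,s^p\tau^q=\frac1{1-zs-\bar z\tau+s\tau}.$$
We use the following known facts.
\begin{enumerate}
\item The $Z_{p,q}$ with $p+q\le d$ form a basis of the polynomials of degree at most $d$. They are orthogonal in $L^2(\DD)$, with squared norms $\pi/(p+q+1)$, and $|Z_{p,q}|\le1$ on $\DD$.
\item The product $Z_{p,q}Z_{p',q'}$ is a convex combination of Zernike polynomials of degree at most $p+q+p'+q'$ \cite{Ko78}.
\item An analytic function on $\DD$ is approximated by polynomials of degree $d$ with an error exponentially small in $d$. For each $\rho>1$, there is a complex neighborhood of $\DD$ in $\C^2$ on which every polynomial of degree $d$ is bounded by $\rho^d$ times its maximum on $\DD$. See \cite{Si62,BG71}.
\end{enumerate}

The generating function shows that $\overline{Z_{p,q}}=Z_{q,p}$, that $Z_{p,0}=z^p$, and that $Z_{p,q}=z^{p-q}$ on $|z|=1$. It also satisfies
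$$(1-s\tau)\,\bar\partial\mathcal Z=\tau\,(1+s\partial_s+\tau\partial_\tau)\mathcal Z.$$
With the convention $Z_{-1,q}=0$, this means that
\begin{equation}\label{zer}
\bar\partial\,(Z_{p,q+1}-Z_{p-1,q})=(p+q+1)Z_{p,q}.
\end{equation}
Consequently, for odd $j$ and $c\in\C$,
\begin{equation}\label{S}
\begin{aligned}
S_j(cZ_{p,q})&=\frac{c\,(Z_{p,q+1}-Z_{p-1,q})}{p+q+1}\qquad(p\ge1),\\
S_j(cZ_{0,q})&=\frac{c\,\bar z^{\,q+1}-\bar c\,z^{2j+q+1}}{q+1}.
\end{aligned}
\end{equation}
The first expression vanishes on the boundary. The second becomes purely imaginary there after division by $z^j$. Neither contains the harmonics $1,\dots,z^{2j}$.

\begin{proof}[Proof of Proposition \ref{prop:flow}]
For $f=\sum f_{p,q}Z_{p,q}$, put
$$|f|_\rho=\sum|f_{p,q}|\,\rho^{p+q},\qquad \|f\|_\rho=\sum(1+p+q)\,|f_{p,q}|\,\rho^{p+q}.$$
By Fact 2, both norms are submultiplicative for $\rho\geq1$. Conjugation preserves them. By Facts 1 and 3, $\|u_0\|_{\rho_1}$ is finite for some $\rho_1>1$. Fix $\rho_0\in(1,\rho_1)$.

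Summing (\ref{zer}) gives
$$\bar\partial Z_{p,q}=\sum_{k\ge0}(p+q-2k)\,Z_{p-k,\,q-1-k},$$
where only the terms with nonnegative indices appear. The formula for $\partial$ is its conjugate. These formulas, together with (\ref{S}), give
$$|\partial f|_\rho\le C\|f\|_\rho,\qquad \|S_jf\|_\rho\le C|f|_\rho,\qquad \|f\|_{\rho'}\le\frac{C}{\rho-\rho'}\,|f|_\rho,$$
uniformly for $\rho_0\le\rho'<\rho\le\rho_1$ and $j\le n$.

By the first two estimates, $(u,h_j)\mapsto S_{j-2}\nabla_jh_j$ is a bounded real bilinear map in the norm $\|\cdot\|_\rho$. So each $h_j$ is a bounded polynomial function of $u$ in this norm. Then
$$N(u)=-2\re\partial(uh_1)$$
is a bounded polynomial map from the norm $\|\cdot\|_\rho$ to the norm $|\cdot|_\rho$. Extend it from real-valued $u$ to complex-valued $u$ by complex multilinearity. By the third estimate, it satisfies the hypotheses of Proposition \ref{CK}.

The Taylor coefficients in $t$ of the solution are determined recursively, so they are real. By Fact 3, the solution and the functions $h_j$ are analytic in $(t,z)$. The solution is positive for small $t$ by continuity.

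Finally, $Z_{p,q}$ has the parity of $p+q$. The operators $\partial$ and $S_j$ reverse parity, and so does $\nabla_j$ when $u$ is even. Hence, if $u_0$ is even and $h$ is odd, the recursion produces only even coefficients of $u_t$ and odd coefficients of the $h_j$.
\end{proof}

\end{document}
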